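\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}
\newtheorem{The}{Theorem}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\newtheorem{Cor}{Corollary}
\newtheorem{Prob}{Problem}

\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\Sp{\operatorname{Sp}}
\def\SO{\operatorname{SO}}
\def\SU{\operatorname{SU}}
\def\K{\operatorname{K}}
\def\SK{\operatorname{SK}}
\def\Spec{\operatorname{Spec}}
\def\Sing{\operatorname{Sing}}
\def\ch{\operatorname{ch}}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\Gm{\mathbb G_m}
\def\Lm{L_{\mathrm{mot}}}
\def\e{\varepsilon}
\def\map{\longrightarrow}
\def\an#1{\langle#1\rangle}

\title[stability and commutators without stability conditions]
{injective stability and commutator formulas\\ without stability conditions}
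\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative ring of any dimension and let $n\ge3$. We prove
that if $n$ is odd, or $-1$ is a square in $R$, then the kernel of
$\K_1(n,R)\to\K_1(n+1,R)$ is annihilated by $n!$. This exponent is optimal.
If $n$ is odd, or $-1$ is a sum of squares, we compute $\SL(n,R)/E(n,R)$
modulo torsion: it is the sum of the Adams eigenspaces of weights
$2,\ldots,n$ in the stable $\K_1$. Under the same assumptions the
Mason--Stothers formula for the commutator of two congruence subgroups, and
the general multiple commutator formula, hold up to an exponent that does not
depend on the ideals or on the dimension. For even $n$ and real rings these
statements are false. The last two results extend to symplectic groups over
non-real rings, and to all Chevalley groups over non-real $\Q$-algebras.
\end{abstract}

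\maketitle

\section*{Introduction}

Vavilov and Zhang \cite{VZ} describe the mixed commutators of relative
\emph{elementary} subgroups in Bak's unitary groups over arbitrary form
rings. Their Problems 7 and 8 concern the commutators of \emph{congruence}
subgroups, and ask when these reduce to elementary ones. As they explain,
this is a question about injective stability and the non-abelian structure
of nonstable $\K_1$, and the expected answers involve the stable rank or the
dimension of the ring.

Here we study what remains true when no such condition is imposed. The
classical formulas then fail. We show that they fail only by torsion of
bounded exponent, apart from an exception that we exhibit.

\subsection{Earlier results}
All rings are commutative with $1$. We write
$\K_1(n,R)=\GL(n,R)/E(n,R)$ and $\SK_1(n,R)=\SL(n,R)/E(n,R)$. More generally,
$G$ denotes the simply connected Chevalley group with an irreducible root
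system $\Phi$ of rank $l\ge2$, and $\K_1(\Phi,R)=G(R)/E(R)$. The principal
congruence subgroup and the relative elementary subgroup of level $I$ are
$G(R,I)$ and $E(R,I)$. The following is due to Bass and Vaserstein
\cite{Vas} and to Mason and Stothers \cite{MS}.

\begin{oldtheorem}
If $n\ge3$ exceeds the stable rank of $R$, then $\K_1(n,R)\to\K_1(n+1,R)$
is injective, and for all ideals $I,J$ one has
$$[\GL(n,R,I),\GL(n,R,J)]=[E(n,R,I),E(n,R,J)].$$
\end{oldtheorem}

The range of injective stability has been improved for special affine
algebras, see \cite{RvdK,BC}, but it still grows with the dimension. Below
this range $\K_1$ can be non-abelian \cite{vdK,Bak}. The basic general result
there is due to Bak \cite{Bak} and to Hazrat and Vavilov \cite{HV}; see
\cite{Vor} for a recent extension.

\begin{oldtheorem}
If $R$ is Noetherian of finite dimension, then $\K_1(\Phi,R)$ is nilpotent.
\end{oldtheorem}

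The work closest to the present paper is that of Asok, Fasel and Hopkins
\cite{AFH}. Over a field that is not formally real, they use Suslin's
matrices to split a localisation of the motivic space $\SL_n$ into spheres,
and they determine the rational type of these spheres. For smooth algebras
over such a field, case (b) of Theorem \ref{rational} below is essentially
contained in their work.

\subsection{The principal result}
Suslin's $n!$ theorem \cite{Sus} says that $(a_0^{n!},a_1,\ldots,a_n)$ is a
row of a matrix in $\SL(n+1,R)$ whenever $(a_0,\ldots,a_n)$ is unimodular.
Our first result is its counterpart for $\K_1$.

\begin{The}\label{main}
Let $R$ be any commutative ring and $n\ge3$. Assume that $n$ is odd or that
$-1$ is a square in $R$. Then
$$g\in\GL(n,R)\cap E(n+1,R)\quad\Longrightarrow\quad g^{n!}\in E(n,R).$$
If $-1$ is a sum of $s$ squares, the same holds with the exponent $2^bn!$,
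where $b$ depends only on $s$.
\end{The}

\subsection{Nonstable $\K_1$ modulo torsion}
A ring is \emph{non-real} if $-1$ is a sum of squares in it. The least number
of squares needed is its \emph{level}. We consider three cases.
\begin{itemize}
\item[(a)] $G=\SL_n$ with $n$ odd, and $R$ is arbitrary.
\item[(b)] $G=\SL_n$ or $\Sp_{2l}$, and $R$ is non-real.
\item[(c)] $G$ is arbitrary, and $R$ is a non-real $\Q$-algebra.
\end{itemize}

Let $\SK_1(R)\otimes\Q=\bigoplus_{d\ge2}\K_1^{(d)}(R)$ be the decomposition
into Adams eigenspaces \cite{Sou}, and write $x^{(d)}$ for the components of
$x$. Let $d_1,\ldots,d_l$ be the degrees of the Weyl group. Fix
representations $\rho_i$ of $G$ such that the $\ch_{d_i}(\rho_i)$ generate
the algebra of its rational polynomial invariants. For $\SL_n$ and $\Sp_{2l}$
all $\rho_i$ are taken to be the natural representation. A homomorphism to a
$\Q$-vector space is a \emph{rationalisation} if its kernel is torsion and
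its image spans the target.

\begin{The}\label{rational}
In cases {\rm(a)}, {\rm(b)} and {\rm(c)} the homomorphism
$$\varphi:\K_1(\Phi,R)\map\bigoplus_{i=1}^l\K_1^{(d_i)}(R),\qquad
g\mapsto\big(\rho_i(g)^{(d_i)}\big)_i,$$
is a rationalisation.
\end{The}

For instance, over every commutative ring $\SK_1(3,R)$ is rationally
$\K_1^{(2)}(R)\oplus\K_1^{(3)}(R)$. In particular, every stably elementary
matrix of degree $3$ has an elementary power.

\subsection{Commutator formulas}

\begin{The}\label{comm}
In cases {\rm(a)}, {\rm(b)} and {\rm(c)} there is an integer $N\ge1$ such
that for all ideals $I,J$ of $R$
$$c\in[G(R,I),G(R,J)]\quad\Longrightarrow\quad c^N\in[E(R,I),E(R,J)].$$
In case {\rm(a)} it depends only on $n$, and otherwise only on $\Phi$ and the
level of $R$. One may replace $\SL_n$ by $\GL_n$. For $\GL_n$ over rings in
which $-1$ is a square, one can take $N=n!\,(n+1)!\cdots(2n-1)!$.
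\end{The}

With $I=J=R$ this says that the commutator subgroup of nonstable $\K_1$ has
bounded exponent. It also gives a multiple commutator formula in which the
number of factors is unrelated to the dimension.

\begin{Cor}\label{multi}
Let $n\ge3$, and let $n$ be odd or $R$ be non-real. For any $m\ge2$ ideals
and any arrangement of brackets, the $N$-th power of each element of
$\llbracket\GL(n,R,I_1),\ldots,\GL(n,R,I_m)\rrbracket$ lies in
$\llbracket E(n,R,I_1),\ldots,E(n,R,I_m)\rrbracket$.
\end{Cor}

For the general linear group both the hypotheses and the primes involved are
sharp.

\begin{The}\label{sharp}
Let $n\ge3$. Over $\C$-algebras the exponent $n!$ in Theorem \ref{main} is
optimal, and every admissible $N$ for $\GL_n$ in Theorem \ref{comm} is
divisible by $1,2,\ldots,2n-1$. For every even $n$ there are $\R$-algebras
for which the kernel in Theorem \ref{main}, respectively the commutator
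subgroup of $\SK_1(n,R)$, has elements of infinite order.
\end{The}

\subsection{Organisation of the paper}
In \S\S\,1--3 we reduce to smooth algebras and set up motivic homotopy theory
over $\Z$. The technical core is \S\,4, which compares the degree $k$ map of
a motivic sphere with the $k$-th power on its loop space. Theorem \ref{main}
follows in \S\,5. Theorem \ref{rational} is proved in \S\S\,6--7, Theorem
\ref{comm} in \S\,8 and Theorem \ref{sharp} in \S\,9. In \S\,10 we say what
is left open, in particular for general form rings.

\section{Reduction to smooth algebras}

A \emph{base ring} $\Lambda$ is a smooth algebra over $\Z$, $\Z[i]$ or $\Q$.
Put
$$\Lambda_s=\Z\big[x_1,\ldots,x_s,y,(1-y)^{-1}\big]\big/
\big(1+y+y^2+x_1^2+\cdots+x_s^2\big).$$
The only singular point in the fibres of this hypersurface is $x=0$, $y=1$
in characteristic $3$, and it has been removed. So $\Lambda_s$ is a base
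ring. It is non-real, since $-1=2+(1+2y)^2+\sum(2x_i)^2$. Every ring of level
at most $s$ is a $\Lambda_s$-algebra, with $y\mapsto0$.

\begin{Lem}\label{smooth}
For every $\Lambda$-algebra $R$ there are a filtered colimit $B$ of smooth
$\Lambda$-algebras and a homomorphism $B\to R$ that induces isomorphisms on
all $\K_1(\Phi,-)$ and on $\SK_1$.
\end{Lem}

\begin{proof}
Write $R$ as a quotient of a polynomial $\Lambda$-algebra, and let $B$ be the
henselisation along the kernel. Then $G(B)\to G(R)$ is onto, because $G$ is
smooth and affine. So is $E(B)\to E(R)$. The kernel of $B\to R$ lies in the
Jacobson radical. Hence the kernel of $G(B)\to G(R)$ lies in the big cell,
and so in $E(B)$.
\end{proof}

These functors commute with filtered colimits, and Adams operations are
natural. It therefore suffices to prove Theorems \ref{main} and
\ref{rational} for smooth algebras over $\Z$, $\Z[i]$, $\Lambda_s$ or
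$\Lambda_s\otimes\Q$, according to the case.

\section{Motivic spaces}

\subsection{Notation}
We work with pointed presheaves of spaces on smooth $\Lambda$-schemes,
extended by continuity to essentially smooth schemes. A motivic space is an
$\A^1$-invariant Nisnevich sheaf. The motivic localisation is $\Lm$, and
$[X,Y]$ is the set of pointed motivic homotopy classes. Unless stated
otherwise, loop spaces and homotopy sheaves are taken after applying $\Lm$.
We use the following facts.

\smallskip
(M1) The functor $\Lm$ preserves finite products and commutes with base
change along morphisms of motivic spaces \cite[Proposition 3.15]{Hoy}.

\smallskip
(M2) Let $G=\SL_n$ or $\Sp_{2l}$, or let $\Lambda\supseteq\Q$. Then
$\Omega BG\simeq G$, and $\Lm G$ agrees on affine schemes with the singular
construction $\Sing G$ \cite[\S\S\,2.2--2.4, 3.3]{AHW}. For $l\ge2$ and a
smooth $\Lambda$-algebra $B$ one has $\K_1(\Phi,B[t])=\K_1(\Phi,B)$
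\cite{Sta}. Hence
$$[(\Spec B)_+,G]=\K_1(\Phi,B).$$
The sheaf $\Lm G$ is connected, since $G=E$ over local rings.

\smallskip
(M3) Put $Q_m=\SL_m/\SL_{m-1}$, the quadric $\sum_{i=1}^m x_iy_i=1$. For even
$m$ it is also $\Sp_m/\Sp_{m-2}$. By \cite[\S\,2.2]{AHW} there are motivic
fibre sequences
$$\SL_{m-1}\map\SL_m\overset{p}{\map}Q_m\overset{\theta}{\map}
B\SL_{m-1}\map B\SL_m,$$
and similarly for $\Sp$. With $T=\A^1/\Gm\simeq\mathbb P^1\simeq\Sigma\Gm$,
one has
$$Q_m\simeq\A^m\setminus0\simeq T\wedge(\A^{m-1}\setminus0)\simeq\Sigma Z_m,
\qquad Z_m=\Sigma^{m-2}\Gm^{\wedge m}.$$
The second equivalence is natural for the maps $z\mapsto uz^k$, $u$ a unit,
of the first coordinate.

\subsection{Connectivity}
The following weak form of Morel's connectivity theorem is valid over our
base rings. See \cite{BK} for sharper results.

\begin{Lem}\label{conn}
If all values of $X$ are $r$-connected, then $(\Lm X)(U)$ is
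$(r-\dim U)$-connected for every smooth affine $U$.
\end{Lem}

\begin{proof}
Consider the property that $X(U)$ is $(r-\dim U)$-connected for all
Noetherian essentially smooth affine $U$. It is preserved by $\Sing$, since
the space $X(U\times\A^q)$ sits in simplicial degree $q$. It is also
preserved by Nisnevich sheafification. Indeed, the stalks over $u\in U$ are
$(r-\dim U+\dim\overline{\{u\}})$-connected, and this bounds the connectivity
of global sections as required \cite[\S\,3]{CM}. Finally, $\Lm$ is a
sequential colimit of iterates of these two functors.
\end{proof}

\section{Degrees}

Multiplication by a unit $u$ defines an endomorphism $\an u$ of $T$. In the
ring $[\Sigma T,\Sigma T]$ put
$$d_\e=\sum_{j=0}^{d-1}\an{(-1)^j},\qquad\delta=1-\an{-1}.$$
The next lemma is standard over fields \cite{Mor,Caz}, and the proofs work
over any base.

\begin{Lem}\label{degree}
The following hold after one simplicial suspension.
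\begin{itemize}
\item[(i)] $\an u\an v=\an{uv}$ and $\an{u^2}=1$.
\item[(ii)] A monic polynomial $f$ of degree $d$, viewed as an endomorphism
of $\mathbb P^1$, has class $d_\e$. If $f=\prod(z-a_i)$ and the differences
of the $a_i$ are units, this class is also $\sum\an{f'(a_i)}$. If $f$ is
separable, it factors through $T\wedge V(f)_+$.
\item[(iii)] The transposition of the two factors $\Gm$ in
$S^2\wedge\Gm\wedge\Gm$ has class $-\an{-1}$.
\end{itemize}
\end{Lem}

\begin{proof}
The matrix $\operatorname{diag}(u,u^{-1})$ is elementary, which gives (i).
Monic polynomials of the same degree are linearly homotopic. The map $f$
factors through $\mathbb P^1/(\mathbb P^1\setminus V(f))$, which is
$T\wedge V(f)_+$ for separable $f$. If $V(f)$ is a disjoint union, this
quotient is a wedge, and $\Sigma f$ is the sum of the corresponding
contributions. A simple root $a$ contributes $\an{f'(a)}$. Induction with
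$z^{d-1}(z+1)$ now gives (ii). The transposition of
$T\wedge T=\A^2/(\A^2\setminus0)$ differs from $\operatorname{diag}(-1,1)$ by
an elementary matrix, which gives (iii).
\end{proof}

In particular, $\delta^2=2\delta$, and $\delta=0$ if $-1$ is a square.

\begin{Lem}\label{delta}
If $\Lambda$ is non-real, then $2^b\delta=0$ for some $b$.
\end{Lem}

\begin{proof}
Let $a$ be the square of a unit, and let $q$ and $q'=q+a$ be units. Apply
Lemma \ref{degree}(ii) to the cubic with roots $0,a,q'$. We get
$\an{q'}+\an{-q}+\an{qq'}=2+\an{-1}$, and multiplication by $\delta$ yields
$$\delta\,(1+\an q)(\an{q'}-1)=0.$$
Suppose that $-1$ is a sum of $r$ squares of units whose partial sums $q_j$
are all units. By induction, $2^{j-1}\delta(\an{q_j}-1)=0$. For $j=r$ this
says $2^r\delta=0$.

Let $O$ be a henselian local ring of a smooth $\Lambda$-scheme. If its residue
characteristic is not $2$, take a shortest representation of $-1$ as a sum of
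squares in the residue field. It lifts to a representation of the above kind,
and $r$ is at most the level of $\Lambda$. In residue characteristic $2$, the
seventh cyclotomic polynomial has a monic cubic factor $f$ over $O$. Over
$O[\zeta]=O[z]/(f)$ we can use $-1=\zeta+\cdots+\zeta^6$. By Lemma
\ref{degree}(ii), a class that vanishes over $O[\zeta]$ is killed by $3_\e$.
Since $3_\e\delta=\delta$, we get $2^6\delta=0$ over $O$.

Let $F$ be the sheaf of pointed maps from $T$ to $\Lm\Sigma T$. We have shown
that a fixed $2^r\delta$ kills all homotopy sheaves $\pi_jF$, $j\ge1$. By the
descent spectral sequence, $(2^r\delta)^{\dim\Lambda+1}$ kills
$\pi_1(F(\Lambda))=[\Sigma T,\Sigma T]$. It remains to use
$\delta^2=2\delta$.
\end{proof}

\section{Power maps on loop spaces}

For topological spheres the results of this section are classical, see
\cite{Coh}. The first lemma is a form of the James splitting. Its
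derivation from (M1) follows Devalapurkar and Haine \cite{DH}.

Let $Z$ be a pointed presheaf with connected values, $Q=\Lm\Sigma Z$, and let
$a:Z\to\Omega Q$ be the canonical map. Write $a_i\in[Z^r,\Omega Q]$ for its
composite with the $i$-th projection.

\begin{Lem}\label{james}
Restriction along the products $a_1\cdots a_r$ is an injective homomorphism
$[\Omega Q,\Omega Q]\to\prod_r[Z^r,\Omega Q]$.
\end{Lem}

\begin{proof}
Let $J$ be the loop space of $\Sigma Z$ computed in presheaves, and let $C$
be the cofibre of $J\to\Omega Q$. By James's theorem,
$\bigvee_r\Sigma(Z^r)\to\Sigma J$ has a homotopy section. So it is enough to
show that $\Sigma C$ is motivically contractible.

Pull the pushout $\Sigma Z=*\sqcup_Z*$ back along $*\to\Sigma Z$ and along
$*\to Q$. For $X=J$ and for $X=\Omega Q$ we obtain compatible diagrams
$X\leftarrow Z\times X\to X$, whose left arrow is the projection. Their
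pushouts are motivically contractible; in the second case this is (M1).
Comparing the cofibres of parallel arrows in the pushout square gives
$\Sigma(Z\wedge X_+)\simeq\Sigma X$, naturally with respect to
$J\to\Omega Q$. Hence $\Sigma C\simeq Z\wedge\Sigma C$, and so
$\Sigma C\simeq Z^{\wedge r}\wedge\Sigma C$ for every $r$. Now apply Lemma
\ref{conn}.
\end{proof}

Let $[k]$ denote $k$ times the identity of $Q_m=\Sigma Z_m$.

\begin{Lem}\label{power}
Let $m\ge3$. The map $\Omega[k]$ is homotopic to the $k$-th power map of
$\Omega Q_m$ in each of the following cases:
\begin{itemize}
\item $m=4$;
\item $m$ is even and $4\mid k$;
\item $2^b\delta=0$ and $2^{b+2}\mid k$.
\end{itemize}
\end{Lem}

\begin{proof}
Put $Z=Z_m$ and $Q=Q_m$. By Lemma \ref{james} we must check that
\begin{equation}\label{identity}
a_1^k\cdots a_r^k=(a_1\cdots a_r)^k\quad\text{in }[Z^r,\Omega Q].
\end{equation}
The quadric $Q_4$ consists of the split octonions of norm one. It is thus an
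$H$-space, so for $m=4$ this group is abelian and there is nothing to prove.

In general, $[a_1,a_2]$ and $[[a_1,a_2],a_3]$ come from unique elements
$c\in[Z^{\wedge2},\Omega Q]$ and $c'\in[Z^{\wedge3},\Omega Q]$. These are
abelian groups, which we write additively. The transposition of the two
copies of $Z$ sends $c$ to $-c$. By Lemma \ref{degree}(iii), on
$\Sigma Z\wedge Z$ it has class
$$(-1)^{(m-2)^2}(-\an{-1})^{m^2}=\an{-1}^m.$$
Thus $(1+\an{-1}^m)c=0$. So $2c=0$ in the second case and $2^{b+1}c=0$ in the
third. In both cases $\binom k2c=0$.

Since $Z$ is a suspension, its reduced diagonal $Z\to Z\wedge Z$ is null.
Hence every iterated commutator in the $a_i$ with a repeated index is
trivial, and $\langle a_1,a_2,a_3\rangle$ has class at most $3$. The
Hall--Witt identity then says that the three cyclic permutations of $c'$ add
up to $0$. A cyclic permutation is a product of two transpositions, so it has
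class $1$. Therefore $3c'=0$. But $c'$ is the Samelson product of $c$ with
$a$, which is additive in $c$, so it is also killed by a power of $2$. Hence
$c'=0$.

It follows that $\langle a_1,\ldots,a_r\rangle$ has class at most $2$. The two
sides of \eqref{identity} then differ by a product of $\binom k2$-th powers
of the $[a_i,a_j]$, and these are trivial.
\end{proof}

\section{Injective stability}

\begin{Lem}\label{suslin}
Let $n\ge2$ and consider $\theta:Q_{n+1}\to B\SL_n$ over $\Z$. Then
$\theta\circ(n!)_\e=0$. If $n$ is odd, then also $\theta\circ\an{-1}=\theta$.
\end{Lem}

\begin{proof}
Since $\SL(n,\Z)$ is generated by elementary matrices, pointed and free
homotopy classes of maps to $B\SL_n$ coincide. The map $\theta$ classifies
the oriented kernel of the universal unimodular row. By (M3) and Lemma
\ref{degree}, raising the first coordinate to the power $n!$ has class
$(n!)_\e$. So the first claim is Suslin's theorem. Changing the sign of the
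first coordinate reverses the orientation of the kernel. In odd rank the
automorphism $-1$ reverses it back.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $n$ is odd, put $\Lambda=\Z$ and $k=n!$. If $n$ is even and $-1$ is a
square, put $\Lambda=\Z[i]$ and $k=n!$. Otherwise put $\Lambda=\Lambda_s$ and
$k=2^bn!$, with $b$ from Lemma \ref{delta}. Since
$$n!-(n!)_\e=\tfrac{n!}2\,\delta,$$
Lemma \ref{suslin} gives $\theta\circ[k]=0$ in each case. Moreover, Lemma
\ref{power} applies to $m=n+1$ and this $k$, because $4\mid n!$ for $n\ge4$.

We may assume that $U=\Spec R$ is smooth over $\Lambda$. By (M2) and (M3)
there is an exact sequence of groups
$$[U_+,\Omega Q_{n+1}]\overset{\Omega\theta}{\map}\SK_1(n,R)\map
\SK_1(n+1,R).$$
So the class of $g$ is $\Omega\theta\circ\gamma$ for some $\gamma$. The class
of $g^k$ is then
$\Omega\theta\circ\gamma^k=\Omega(\theta\circ[k])\circ\gamma=1$.
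\end{proof}

\section{Weights over non-real rings}

On smooth $\Lambda$-schemes, rational $\K$-theory is the direct sum of
$\A^1$-invariant sheaves of spectra $\K^{(d)}$, its Adams eigenspaces
\cite{Riou}. Put $W_d=\Sigma^{-1}\K^{(d)}$. For the stable group $\SL$, the
natural map to $\Omega^\infty\bigoplus_{d\ge2}W_d$ is a rationalisation on
homotopy sheaves. The representations $\rho_i$ define a loop map
\begin{equation}\label{ch}
G\map\Omega^\infty(W_{d_1}\oplus\cdots\oplus W_{d_l}),
\end{equation}
which induces $\varphi$.

\begin{Lem}\label{local}
If \eqref{ch} is a rationalisation on homotopy sheaves over $\Lambda$, then
$\varphi$ is a rationalisation for every $\Lambda$-algebra.
\end{Lem}

\begin{proof}
By \S\,1 it suffices to treat a smooth affine $U$. The map $\varphi$ is
induced on $\pi_1$ of sections over $U$ by the delooping of \eqref{ch}. This
is a map of simply connected Nisnevich sheaves, so their Postnikov towers
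are principal. The cohomology of $U$ commutes with $\otimes\,\Q$ and vanishes
above $\dim U$. The claim follows by induction on the tower, using the
exactness of localisation of nilpotent groups, as for function spaces in
\cite[Chapter II]{HMR}.
\end{proof}

The first part of the next proof is the argument of \cite{AFH}. Lemmas
\ref{delta} and \ref{power} make it available over our base rings.

\begin{Lem}\label{nonreal}
Let $\Lambda$ be non-real, and let $G$ be $\SL_n$, $n\ge2$, or $\Sp_{2l}$.
Then \eqref{ch} is a rationalisation on homotopy sheaves.
\end{Lem}

\begin{proof}
Let $\pi$ stand for a stalk of $\pi_j\otimes\Q$, $j\ge1$, or for the functor
$[Z_q,-]\otimes\Q$, $q\ge4$. By Lemma \ref{suslin}, for $m\ge3$ there is a map
$s_m:Q_m\to\SL_m$, defined over $\Z$, with $p\circ s_m=((m-1)!)_\e$. Let $s_2$
be the identity. By Lemma \ref{delta}, $((m-1)!)_\e$ divides an integer $k$
to which Lemma \ref{power} applies. So $p\circ s_m$ is invertible on
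rational homotopy groups. The fibre sequences (M3) therefore give
$$\pi\SL_n=\bigoplus_{m=2}^n s_{m*}(\pi Q_m),\qquad2\le n\le\infty.$$
The class of $s_m$ lies in
$\widetilde\K_1(Q_m)=\widetilde\K_0(T^{\wedge m})$, which over $\Z$ has pure
weight $m$. Thus the $m$-th summand maps into $\pi W_m$. For $n=\infty$ the
sum of these maps is bijective, so each of them is. This proves the claim for
$\SL_n$. It also identifies the weight $m$ component on $\pi\SL_m$ with $p_*$.

Let $q\ge4$ be even. We have $[Z_q,\SL]=0$, since
$\widetilde\K_0(\A^q\setminus0)=0$. By the above decomposition all groups
$[Z_q,Q_m]$ are torsion. By (M3), so is
$[Z_q,\Sp_{q-2}]=[Q_q,B\Sp_{q-2}]$. Hence some $[k]$ with $4\mid k$ lifts to
a map $Q_q\to\Sp_q$. By Lemma \ref{power} we get exact sequences
$$0\map\pi\Sp_{q-2}\map\pi\Sp_q\map\pi Q_q\map0.$$
The last map is the weight $q$ component, so the claim for $\Sp_{2l}$ follows
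by induction from $\Sp_2=\SL_2$.
\end{proof}

This proves Theorem \ref{rational} in case (b).

\section{Real rings and other Chevalley groups}

In this section we first work over $\Q$, with $\A^1$-invariant Nisnevich
sheaves of rational spectra. Such an object is \emph{$1$-effective} if it lies
in the localising subcategory generated by the $\Gm\wedge U_+$. Let
$\sigma^\infty$ be the functor that inverts $\Gm$. We use the following facts
about a field $F$ of characteristic $0$.

\smallskip
(S1) If $C$ is $1$-effective and bounded below, and $\sigma^\infty C=0$, then
$C=0$. This is Bachmann's conservativity theorem \cite{Ba2}.

\smallskip
(S2) The rational stable motivic category of $F$ is the product of a plus
part and a minus part. The plus part is the category of rational motives
\cite[\S\,16.2]{CD}. On it, finite extensions of $F$ are conservative, and
complex realisation is conservative on compact mixed Tate motives. The minus
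part is zero if $F$ is non-real. For $F=\Q$, real realisation kills the plus
part and identifies the minus part with the derived category of $\Q$-vector
spaces \cite{Ba1}.

\begin{Lem}\label{charzero}
Over $\Q$, the map \eqref{ch} is a rationalisation on the stalks of homotopy
sheaves at all points with non-real residue field. If $G=\SL_n$ with $n$ odd,
this holds at all points.
\end{Lem}

\begin{proof}
We first express the rational homotopy sheaves of $G$ by a spectrum. Let $P$
be the endomorphism of the sheaf $\Sigma^\infty(\Lm G)\otimes\Q$ induced by
$g\mapsto g^2$. By the Milnor--Moore theorem, applied to stalks, its homotopy
sheaves are $\bigoplus_{r\ge1}\operatorname{Sym}^r(\pi_*G\otimes\Q)$, and $P$
acts on the $r$-th summand by $2^r$. So this spectrum is the direct sum, over
$r$, of the fibres of its maps to the telescopes of $P-2^r$. Let $L(G)$ be
the summand with $r=1$. Its homotopy sheaves are $\pi_*G\otimes\Q$. They are
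strictly $\A^1$-invariant \cite{Mor}, so $L(G)$ is $\A^1$-invariant. Hence
$L(G)$ is also the corresponding summand of
$M(G)=\Lm\Sigma^\infty G\otimes\Q$.

Realisations commute with telescopes. So the complex and real realisations of
$L(G)$ are $\pi_*G(\C)\otimes\Q$ and $\pi_*G(\R)\otimes\Q$. The cofibre of a
dense open immersion is $1$-effective, and $G$ is rational, so the reduced
spectrum $M(G)$ is $1$-effective. By the Bruhat decomposition its motive is
mixed Tate. Both properties pass to $L(G)$.

We have $L(\SL)=\bigoplus_{d\ge2}W_d$, so each $W_d$ is $1$-effective and
bounded below. By Lemma \ref{nonreal}, over $\Q(i)$ one has
$L(\SL_d)=W_2\oplus\cdots\oplus W_d$. Thus the motive of $W_d$ is compact
mixed Tate over $\Q(i)$, and its complex realisation is the summand
$\pi_{2d-1}(\SU)\otimes\Q$ of $\pi_*(\SU)\otimes\Q$.

Let $C$ be the cone of the map $L(G)\to\bigoplus W_{d_i}$ induced by
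\eqref{ch}. By the choice of the $\rho_i$, its complex realisation is zero. By
(S2), the plus part of $\sigma^\infty C$ vanishes. So by (S1), $C$ vanishes
over every non-real field. Its homotopy sheaves are strictly
$\A^1$-invariant, so their stalks embed in their values on fraction fields.
A henselian local $\Q$-algebra with non-real residue field is non-real. This
proves the first claim.

Now let $G=\SL_n$ with $n$ odd. The map
$\pi_*(\SO)\otimes\Q\to\pi_*(\SU)\otimes\Q$ is injective, with image the part
of degrees $3,7,11,\ldots$. It comes from the natural transformation from
real to complex realisation, so it respects the summands $W_d$. Hence the
real realisation of $W_2\oplus\cdots\oplus W_n$ is the part of
$\pi_*(\SO)\otimes\Q$ of degrees $3,7,\ldots,2n-3$. As $n$ is odd,
$\pi_*(\SO(n))\otimes\Q$ maps isomorphically onto this part. So the minus
part of $\sigma^\infty C$ vanishes too, and $C=0$.
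\end{proof}

\begin{proof}[End of the proof of Theorem \ref{rational}]
Case (c) follows from Lemmas \ref{local} and \ref{charzero}. In case (a) we
take $\Lambda=\Z$ and consider the stalk at a henselian local ring $O$. By
(M2), it does not depend on the base ring over which $O$ is viewed.

If the residue field of $O$ is formally real, then $O$ is a $\Q$-algebra and
Lemma \ref{charzero} applies. Otherwise $O$ is non-real by Hensel's lemma; in
residue characteristic $2$ use that $-7$ is a square. So $O$ is essentially
smooth over a non-real base ring, and Lemma \ref{nonreal} applies. We
conclude by Lemma \ref{local}.
\end{proof}

\section{Commutators of congruence subgroups}

We pass from torsion to bounded torsion, and then to ideals, by means of
generic elements, in the spirit of Stepanov \cite{Ste}.

\begin{Lem}\label{bounded}
In cases {\rm(a)}, {\rm(b)} and {\rm(c)}, for every $q\ge\max\dim\rho_i$
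there is an $N_0\ge1$ such that $g^{N_0}\in E(R)$ whenever $g\in G(R)$ and all
$\rho_i(g)$ lie in $E(q,R)$. It depends only on $\Phi$, $q$ and, in cases
{\rm(b)} and {\rm(c)}, the level.
\end{Lem}

\begin{proof}
Let $\Lambda$ be $\Z$, $\Lambda_s$ or $\Lambda_s\otimes\Q$, respectively. Let
$(u_1,\ldots,u_l)$ be the generic point of $\SL_q^{\,l}$ over $\Lambda$. By
Theorem \ref{rational} there are $N_1\ge1$ and a morphism of schemes
$f:\SL_q^{\,l}\to G$ with $\varphi(f)=N_1(u_i^{(d_i)})_i$. The class of $f(1)$
is torsion. Replacing $f$ by a power, we may assume that $f(1)$ is
elementary. By homotopy invariance (M2), $f$ sends any tuple of elementary
words with indeterminate parameters to an elementary element. So it maps
$E(q,R)^l$ into $E(R)$ for every $\Lambda$-algebra $R$.

Let $u$ be the generic point of $G$. The elements
$f(\rho_1(u),\ldots,\rho_l(u))$ and $u^{N_1}$ have the same image under
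$\varphi$, so their classes differ by a torsion element. By Theorem B they
generate a nilpotent group, whose torsion subgroup is finite. Hence their
$N_2$-th powers agree for some $N_2\ge1$. Specialise $u$ to $g$ and take
$N_0=N_1N_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comm}]
Let $H$ be $G$, or $\GL_n$ if $G=\SL_n$. By Whitehead's lemma,
$[\GL(m,R),\GL(m,R)]\le E(2m,R)$. So Lemma \ref{bounded} gives an $N_0$ such
that $c^{N_0}\in E(R')$ for all $R$-algebras $R'$ and all
$c\in[H(R'),H(R')]$. For $\GL_n$ with $-1$ a square, repeated use of Theorem
\ref{main} allows $N_0=n!\cdots(2n-1)!$.

Now let $c=\prod_{j=1}^r[g_j,h_j]^{\pm1}$ with $g_j\in H(R,I)$ and
$h_j\in H(R,J)$. Let $R_1,R_2$ be two copies of the coordinate ring $R[H^r]$,
with augmentation ideals $I_1,I_2$. Put
$$R'=R_1\otimes_RR_2,\qquad I'=I_1R',\qquad J'=I_2R'.$$
By specialisation it suffices to treat the case where $(g_j)$ and $(h_j)$ are
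the two generic points over $R'$. Put $M=[E(R',I'),E(R',J')]$ and
$M'=M\cdot E(R',I'J')$. These groups are normal in $E(R')$, and trivial both
modulo $I'$ and modulo $J'$.

We have $R'=R\oplus I_1\oplus I_2\oplus I'J'$. The groups $E(R_1,I_1)$ and
$E(R_2,I_2)$ are normalised by $E(R)$ and commute modulo $M'$. Therefore
$$c^{N_0}=e_0e_1e_2z,\qquad e_0\in E(R),\quad e_i\in E(R_i,I_i),\quad
z\in M'.$$
Reducing modulo $I'+J'$, then modulo $J'$ and modulo $I'$, we find
$e_0=e_1=e_2=1$. So $c^{N_0}\in M'$.

In the linear case $M'=M$. In the other cases the Chevalley commutator
formula shows that $M$ contains all root elements $x_\alpha(2t)$,
$t\in I'J'$. Also $M'/M$ is abelian, because $I'J'\subseteq I'\cap J'$. Thus
$M'/M$ has exponent at most $2$, and $N=2N_0$ will do.
\end{proof}

\begin{proof}[Proof of Corollary \ref{multi}]
Let $I$ and $J$ be the products of the ideals on the two sides of the
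outermost bracket. The first group is contained in
$[\GL(n,R,I),\GL(n,R,J)]$. The second equals $[E(n,R,I),E(n,R,J)]$ by the
elementary multiple commutator formula \cite{HVZ}.
\end{proof}

\section{Sharpness}

\begin{proof}[Proof of Theorem \ref{sharp}]
For a commutative Banach algebra $R$, the group $E(n,R)$ is the identity
component of $\SL(n,R)$. For $R=C(S^{2n},\C)$ we get
$\SK_1(n,R)=\pi_{2n}\SU(n)=\Z/n!$ and $\SK_1(n+1,R)=0$.

Let $i,j\le n\le q$ and $i+j=q+1$. By Bott \cite{Bott}, the Samelson product
of generators of $\pi_{2i-1}\mathrm U(n)$ and $\pi_{2j-1}\mathrm U(n)$ has
order
$$\frac{q!}{(i-1)!\,(j-1)!}=i\binom qi=q\binom{q-1}{i-1}$$
in $\pi_{2q}\mathrm U(q)$. It is represented by a commutator in $\GL_n$ over
$C(S^{2i-1}\times S^{2j-1},\C)$, so this order divides $N$. Taking first
$q=n$ and then $i=n$, we see that $1,\ldots,2n-1$ all divide $N$.

Let $n$ be even. Over $C(S^{n-1},\R)$, the clutching function of the tangent
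bundle of $S^n$ has infinite order in $\SK_1(n,-)$ and dies in
$\SK_1(n+1,-)$.

Finally, let $X=S^{n-1}\times S^{n-1}$. Let $R$ be the algebra of continuous
complex functions on the cone over $X$ that are real on $X$. Then
$\SK_1(n,R)=[X,\Omega V]$, where $V=\SU(n)/\SO(n)$. The space $V$ classifies
oriented real bundles of rank $n$ with trivialised complexification. So the
rational Euler class $e$ on $V$ satisfies $e^2=\pm c_n=0$. The tangent bundle
of $S^n$ gives $x\in\pi_nV$ with $x^*e\ne0$. If the Whitehead product
$[x,kx]$ vanished for some $k\ne0$, we would get a map $S^n\times S^n\to V$
on which $e^2\ne0$. So $[x,x]$ has infinite order. Hence so does the
commutator of the two elements of $[X,\Omega V]$ defined by $x$.
\end{proof}

\section{Final remarks}

\subsection{General form rings}
We have not treated Problems 7 and 8 of \cite{VZ} for general form rings.
Theorem \ref{comm} cannot hold there as stated. Indeed, $\GL(2n,R)$ is Bak's
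unitary group of $R\times R$ with the exchange involution, and Theorem
\ref{sharp} applies to it. The commutator constructed in \S\,9 comes from a
quadratic relation between characteristic classes, which suggests the
following.

\begin{Prob}
Compute nonstable unitary $\K_1$ modulo torsion over commutative form rings.
Which multiple commutator formulas hold there up to bounded exponent?
\end{Prob}

\subsection{Other characteristics}
For types other than $\mathrm A_l$ and $\mathrm C_l$, our proof uses
characteristic $0$ through (S1).

\begin{Prob}
Prove Theorems \ref{rational} and \ref{comm} for all Chevalley groups over
all non-real rings.
\end{Prob}

\subsection{Exact exponents}
For $\GL_n$ over rings containing $\sqrt{-1}$, the optimal $N$ in Theorem
\ref{comm} is a multiple of $\operatorname{lcm}(1,\ldots,2n-1)$ and a divisor
of $n!\cdots(2n-1)!$.

\begin{Prob}
Find this $N$, and the exact symplectic analogue of Theorem \ref{main}.
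\end{Prob}

\begin{thebibliography}{99}

\bibitem{AFH} A.~Asok, J.~Fasel, M.~Hopkins, \emph{Localization and nilpotent
spaces in $\A^1$-homotopy theory}, Compos. Math. 158 (2022).

\bibitem{AHW} A.~Asok, M.~Hoyois, M.~Wendt, \emph{Affine representability
results in $\A^1$-homotopy theory II}, Geom. Topol. 22 (2018).

\bibitem{Ba1} T.~Bachmann, \emph{Motivic and real \'etale stable homotopy
theory}, Compos. Math. 154 (2018).

\bibitem{Ba2} T.~Bachmann, \emph{The zeroth $\mathbb P^1$-stable homotopy sheaf
of a motivic space}, J. Inst. Math. Jussieu 22 (2023); arXiv:2003.12021.

\bibitem{Bak} A.~Bak, \emph{Nonabelian $K$-theory: the nilpotent class of
$K_1$ and general stability}, $K$-Theory 4 (1991).

\bibitem{BC} S.~Banerjee, K.~Chakraborty, \emph{Improved injective stability
for relative $\mathrm{K_1Sp}$-groups}, arXiv:2604.09476.

\bibitem{Bott} R.~Bott, \emph{A note on the Samelson product in the classical
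groups}, Comment. Math. Helv. 34 (1960).

\bibitem{BK} T.~Bouis, A.~Kundu, \emph{$\A^1$-connectivity of motivic spaces},
preprint.

\bibitem{Caz} C.~Cazanave, \emph{Algebraic homotopy classes of rational
functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem{CD} D.-C.~Cisinski, F.~D\'eglise, \emph{Triangulated categories of
mixed motives}, Springer, 2019.

\bibitem{CM} D.~Clausen, A.~Mathew, \emph{Hyperdescent and \'etale
$K$-theory}, Invent. Math. 225 (2021).

\bibitem{Coh} F.~Cohen, \emph{A course in some aspects of classical homotopy
theory}, in Lecture Notes in Math. 1286, Springer, 1987.

\bibitem{DH} S.~Devalapurkar, P.~Haine, \emph{On the James and Hilton--Milnor
splittings, and the metastable EHP sequence}, Doc. Math. 26 (2021).

\bibitem{HV} R.~Hazrat, N.~Vavilov, \emph{$K_1$ of Chevalley groups are
nilpotent}, J. Pure Appl. Algebra 179 (2003).

\bibitem{HVZ} R.~Hazrat, N.~Vavilov, Z.~Zhang, \emph{The commutators of
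classical groups}, J. Math. Sci. 222 (2017); arXiv:1510.07143.

\bibitem{HMR} P.~Hilton, G.~Mislin, J.~Roitberg, \emph{Localization of
nilpotent groups and spaces}, North-Holland, 1975.

\bibitem{Hoy} M.~Hoyois, \emph{The six operations in equivariant motivic
homotopy theory}, Adv. Math. 305 (2017).

\bibitem{vdK} W.~van der Kallen, \emph{A module structure on certain orbit
sets of unimodular rows}, J. Pure Appl. Algebra 57 (1989).

\bibitem{MS} A.~Mason, W.~Stothers, \emph{On subgroups of $\GL(n,A)$ which are
generated by commutators}, Invent. Math. 23 (1974).

\bibitem{Mor} F.~Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture
Notes in Math. 2052, Springer, 2012.

\bibitem{RvdK} R.~Rao, W.~van der Kallen, \emph{Improved stability for $SK_1$
and $WMS_d$ of a non-singular affine algebra}, Ast\'erisque 226 (1994).

\bibitem{Riou} J.~Riou, \emph{Algebraic $K$-theory, $\A^1$-homotopy and
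Riemann--Roch theorems}, J. Topol. 3 (2010).

\bibitem{Sou} C.~Soul\'e, \emph{Op\'erations en $K$-th\'eorie alg\'ebrique},
Canad. J. Math. 37 (1985).

\bibitem{Sta} A.~Stavrova, \emph{Chevalley groups of polynomial rings over
Dedekind domains}, J. Group Theory 23 (2020).

\bibitem{Ste} A.~Stepanov, \emph{Structure of Chevalley groups over rings via
universal localization}, J. Algebra 450 (2016).

\bibitem{Sus} A.~Suslin, \emph{On stably free modules}, Mat. Sb. 102 (1977).

\bibitem{Vas} L.~Vaserstein, \emph{On the stabilization of the general linear
group over a ring}, Mat. Sb. 79 (1969).

\bibitem{VZ} N.~Vavilov, Z.~Zhang, \emph{Commutators of relative and
unrelative elementary unitary groups}, arXiv:2004.00576.

\bibitem{Vor} E.~Voronetsky, \emph{Nilpotency of locally isotropic
$\mathrm K_1$-functor}, arXiv:2608.17488.

\end{thebibliography}

\end{document}
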